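\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\GL}{{\rm GL}}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\Ind}{{\rm Ind}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\sN}{\mathsf N}
\newcommand{\bp}{\mathbf p}
\newcommand{\bxi}{\boldsymbol\xi}
\newcommand{\st}[2]{\par\medskip\noindent{\bf #1}\ \ {\it #2}\par\medskip}
\newcommand{\pf}{{\it Proof}.\ }

\title{Non-solvable base change, induction and descent for totally real and CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{\bf Introduction}

Let $E/F$ be an extension of number fields. Restriction and induction of local Langlands parameters attach to a cuspidal automorphic representation $\pi$ of $\GL(n,\A_F)$ an admissible representation $\pi_E$ of $\GL(n,\A_E)$, and to a cuspidal representation $\Pi$ of $\GL(m,\A_E)$ an admissible representation $\Ind_E^F\Pi$ of $\GL(m[E:F],\A_F)$. Functoriality predicts that both are automorphic. In this paper cuspidal representations are unitary, and {\it isobaric} means an isobaric sum of such representations. We prove

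\st{Theorem A}{Let $E$ be a totally real or CM field and $F$ any subfield. Then $\pi_E$ and $\Ind_E^F\Pi$ are isobaric automorphic representations, for all cuspidal $\pi$ on $\GL(n)/F$ and $\Pi$ on $\GL(m)/E$.}

The Galois closure of $E/F$ may have any Galois group, and $\pi$ and $\Pi$ need not be algebraic or self-dual. We can also describe the cuspidal image and the fibres of base change.

\st{Theorem B}{Suppose moreover that $E/F$ is Galois with group $\Gamma$, and let $\Pi$ be a $\Gamma$-invariant cuspidal representation of $\GL(n,\A_E)$. Then $\Pi\otimes\chi\simeq\pi_E$ for some cuspidal $\pi$ and some $\Gamma$-invariant Hecke character $\chi$ of finite order. If $H^2(\Gamma,\C^*)=0$, one can take $\chi=1$. Given $\chi$, the representation $\pi$ is unique up to twisting by a character of $\Gamma$.}

One consequence is that potential automorphy, in the form in which it is usually proved, implies automorphy. We call a Galois representation {\it modular} if it matches a twist of a cuspidal representation at almost all places.

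\st{Corollary C}{Let $E/F$ be as in Theorem B, and let $r$ be an $\ell$-adic representation of $\Gal(\overline F/F)$ which is modular over $E^H$ for every solvable subgroup $H$ of $\Gamma$. Then $r$ is modular over $F$. In particular, the following are modular:
\begin{enumerate}
\item[(a)] every abelian surface $A$ over a totally real field with ${\rm End}_{\overline\Q}(A)=\Z$;
\item[(b)] every irreducible, regular, totally odd, polarizable weakly compatible system over a totally real or CM field.
\end{enumerate}}

\st{Corollary D}{Let $E/F$ be as in Theorem A, with Galois closure $\tilde E$. Every irreducible representation of $\Gal(\tilde E/F)$ satisfies the strong Artin conjecture. For every cuspidal $\pi$ over $F$, the ratio $L(s,\pi_E)/L(s,\pi)$ is the standard $L$-function of an isobaric representation; in particular so is $\zeta_E(s)/\zeta_F(s)$.}

For towers of cyclic extensions, Theorem A holds over all number fields by Langlands [La] and Arthur--Clozel [AC]. Non-normal cubic extensions were treated in low rank in [JPSS1], and quartic extensions of type $A_4$ recently in [Wa]. In section 9 of [Ra], Ramakrishnan drew attention to the problem of the automorphy of $\pi_E$ for general $E$. He called the last assertion of Corollary D the {\it strong Dedekind conjecture}, and proved it for certain solvable extensions of degree $3^a$. The solvable case of Theorem B is due to Rajan and Clozel--Rajan ([Rj], [CR]), and we use it. Getz [Gz] proposed a trace formula approach to the non-solvable case. Non-solvable base change to totally real fields was proved for holomorphic forms on $\GL(2)/\Q$ by Dieulefait [Di], following Hida; see [X] for some real quadratic base fields. Proofs of the holomorphy of Artin $L$-functions have recently been announced (see [Li]). We do not use them; holomorphy is known to imply automorphy only in small dimensions.

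\medskip

The proof of Theorem A has an analytic half and an arithmetic half. We write RACSDC for regular algebraic, conjugate self-dual, cuspidal. The words {\it datum} (an admissible representation with mild bounds) and {\it nice} are defined in section 1. Let $K/F$ be a CM extension of a totally real field. A {\it local condition of rank $N$} consists of a non-empty finite set $T$ of finite places of $F$ split in $K$ and, for each $v\in T$, a place $\tilde v|v$ and a supercuspidal representation $\tau_v^0$ of $\GL(N,K_{\tilde v})$. A representation $\tau$ {\it satisfies} it if each $\tau_{\tilde v}$ is an unramified twist of $\tau^0_v$.

The analytic half is a converse theorem in which one twists only by representations having Galois representations attached to them.

\st{Theorem E}{Let $\Sigma$ be a datum of rank $n$ over $K$, and fix a local condition of rank $2n+1$. Suppose that at some place $v_0$ inert in $K$, $\Sigma$ is the twist of an unramified representation by a tame character $\eta$ which is non-trivial on $\mathcal O_{F_{v_0}}^*$. If $L(s,\tau\times\Sigma)$ is nice for every RACSDC representation $\tau$ of $\GL(2n+1,\A_K)$ satisfying the local condition, then $\Sigma$ agrees with an isobaric representation at all finite places prime to the residue characteristics of $T\cup\{v_0\}$.}

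The arithmetic half is base change for these twisting representations.

\st{Theorem F}{Let $E/F$ be an extension of totally real fields, $N\ge5$ a prime, and $K=F(\sqrt{-d})$ with $d>3$ a prime unramified in $E$. There is a local condition of rank $N$, which can be chosen away from any given finite set of primes, such that $\tau_{EK}$ is cuspidal automorphic for every RACSDC representation $\tau$ of $\GL(N,\A_K)$ satisfying it.}

For Theorem E we apply the Rankin--Selberg integral for ${\rm U}(2n+1)\times\GL(n)$ to Poincar\'e series built from one rapidly decaying discrete series coefficient and from test functions of shrinking $p$-adic support. The two sides of the functional equation are concentrated on affine subspaces which meet in single rational points. Hence a certain distribution made from $\Sigma$ is a sum of point masses, and its mass at the origin is automorphic. The use of a family of holomorphic forms to prove a converse theorem goes back to Venkatesh ([Ve]; see also [BFL]), and the formal Whittaker expansion is that of Cogdell and Piatetski-Shapiro [CPS].

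For Theorem F we follow Dieulefait's strategy of joining $\tau$ by congruences to a form induced from a character. Residual images are controlled by auxiliary ramification, as in Khare--Wintenberger [KW]. Instead of exhibiting a chain of congruences, we show by positivity that a suitable Hecke algebra has connected spectrum; compare Mazur [Ma, II.10]. The automorphy lifting theorems that we need are stated in section 5.

Section 2 deduces Theorem A from Theorems E and F. These are proved in sections 3--4 and 5--6. Theorem B and the corollaries are proved in section 7.

\section{\bf Preliminaries}

We identify irreducible admissible representations with their parameters. A {\it datum} of rank $n$ over a number field $k$ is an irreducible admissible representation $\Sigma=\otimes\Sigma_v$ of $\GL(n,\A_k)$ with two properties. First, each irreducible constituent of each parameter $\Sigma_v$ is the twist of a tempered parameter by $|\cdot|^x$ with $|x|<1/2$; in particular $\Sigma_v$ is generic. Second, the sum over unramified places
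$$
\sum_v\sum_{j\ge1}j^{-1}\,|{\rm tr}\,\Sigma_v({\rm Frob}_v^j)|^2q_v^{-js}\leqno(1.1)
$$
converges for $s>1$, and so does its analogue for $\Sigma^\vee$. Isobaric representations are data by [JS]. Data are stable under direct sums, unitary twists, restriction and induction. We call a datum {\it automorphic} if it is isobaric.

A completed $L$-function is {\it nice} if it is entire, is bounded in vertical strips and has the standard functional equation. Its partial $L$-functions are then entire, and polynomially bounded in vertical strips. For isobaric $\pi,\pi'$, the function $L(s,\pi\times\pi')$ is nice unless a constituent of $\pi'$ is a twist by $|\cdot|^{it}$ of a constituent of $\pi^\vee$ ([JPSS2], [JS], [GS]).

The first lemma is a variant of the descent criterion of [BR] and [Ra, Proposition 7.9].

\st{Lemma 1.2}{Let $\Sigma$ be a datum over a totally real field $F$. Suppose that for every large prime $d$, its restriction to $F(\sqrt{-d})$ agrees with an isobaric representation at all finite places. Then so does $\Sigma$.}

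\pf Choose primes $d_j\to\infty$ such that the first $j$ primes split in $\Q(\sqrt{-d_j})$, and let $\Xi_j$ be the isobaric representation over $K_j=F(\sqrt{-d_j})$. Renumber so that $\Xi_0=\pi_1\boxplus\dots\boxplus\pi_k$ has the least number of constituents. For large $j$, the quadratic character of $K_0K_j/K_0$ is ramified at a place where all the $\pi_i$ and $\pi_i^c$ are unramified. So the $\pi_i$ stay cuspidal over $K_0K_j$. By minimality of $k$, their base changes are those of the constituents of $\Xi_j$. Hence $\pi_i^c$ and $\pi_i$ have the same base change, and so $\pi_i^c\simeq\pi_i$.

Thus $\pi_i$ descends to some $\Pi_i$ over $F$, and $\Xi_j$ is the base change of $\boxplus_i\,\Pi_i\otimes\delta^{e_{ij}}$, where $\delta$ is the character of $K_0/F$ and $e_{ij}\in\{0,1\}$. Pass to a subsequence on which the $e_{ij}$ do not depend on $j$. Every finite place splits in some $K_j$ of this subsequence. \qed

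\st{Lemma 1.3}{Let $F$ be totally real, and let the datum $\Sigma$ agree with an isobaric $\Xi$ at all finite places. Suppose that $L(s,\Sigma_k\otimes\chi)$ is meromorphic with the standard functional equation for all unitary Hecke characters $\chi$ of $k$, where $k$ is $F$ or one fixed CM quadratic extension $K$. Then $\Sigma\simeq\Xi$.}

\pf The archimedean $\gamma$-factors of $\Sigma_k\otimes\chi$ and $\Xi_k\otimes\chi$ have the same product. At a real place $v$ write $\Sigma_v|_{\C^*}=\oplus\, z^{a_j}\bar z^{b_j}$. Take $k=K$ and $\chi$ of infinity type $(z/\bar z)^{m_v}$ with all $m_v$ large. Raising one $m_v$ by $1$ multiplies the product by a constant times
$$\prod_j(1-s-b_j+m_v)/(s+a_j+m_v).$$
So $\Sigma_v$ and $\Xi_v$ have the same multisets $\{a_j\}$ and $\{b_j\}$. The conditions $a_j-b_j\in\Z$ and $|\Re(a_j+b_j)|<1$ determine how these are paired, since in each class modulo $\Z$ the pairing must reverse the order.

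Therefore $\Sigma_v$ and $\Xi_v$ can differ only in the signs of their one-dimensional constituents $|\cdot|^a{\rm sgn}^\epsilon$. Up to a constant, the ratio of their $\gamma$-factors is $\prod_a\tan(\pi(s+a)/2)^{n_a}$, where the integers $n_a$ record the discrepancy. Twisting by ${\rm sgn}$ inverts this ratio. As $F$ has characters of finite order with arbitrary signs, each ratio is constant. Since $|\Re a|<1/2$, all $n_a$ vanish. \qed

\st{Lemma 1.4}{Let $M_0\subset M$ be CM fields and $\Sigma$ a datum over $M$. If $\Ind_M^{M^+}(\Sigma\otimes\chi_M)$ is automorphic for every unitary Hecke character $\chi$ of $M_0$, then $\Sigma$ is automorphic.}

\pf Let $\mathcal R$ be the free abelian group on the cuspidal representations over $M$. Its elements are determined by their local components. For $\psi=(\chi^c/\chi)_M$, the datum $A_\psi=\Sigma\oplus\psi\Sigma^c$ is automorphic. The elements $B_\psi=A_\psi-A_1$ of $\mathcal R$ satisfy $(\psi'-1)B_\psi=(\psi-1)B_{\psi'}$.

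Take $\psi_1$ of infinite order, and $\psi_2$ ramified at a place where $\psi_1$ and the constituents of $B_{\psi_1}$ are unramified. In $\mathcal R/(\psi_1-1)\mathcal R$, the elements $B_{\psi_1}$ and $\psi_2B_{\psi_1}$ are equal and have disjoint supports. Hence $B_{\psi_1}=(\psi_1-1)C$ with $C\in\mathcal R$. As $\psi_1-1$ is injective on $\mathcal R$, we get $B_\psi=(\psi-1)C$ for all $\psi$.

At each place $w$, the virtual parameter $\Sigma^c_w-C_w$ is then invariant under twists of arbitrarily large order, so it is zero. Finally $A_\psi=C^c+\psi C$, and the two terms have disjoint supports when $\psi$ is a high power of $\psi_1$. So $C$ has non-negative coefficients. \qed

\st{Lemma 1.5}{Let $\Sigma$ be a datum over $k$ and $S$ a finite set of places containing the infinite ones. Suppose that $\Sigma^S$ embeds in the space of smooth functions of uniform moderate growth on $\GL(n,k)\backslash\GL(n,\A_k)$. Then $\Sigma$ agrees with an isobaric representation outside $S$.}

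\pf By [MW, I.3.4], some constant term of these functions pairs non-trivially with a cuspidal representation $\sigma$ of a Levi subgroup $L$, the pairing being taken over $L(k)\backslash L(\A_k)^1$. This gives a non-zero map from the Jacquet module of $\Sigma^S$ to $\sigma^S\otimes\mathcal F$, where $\mathcal F$ is the space spanned by the resulting functions on the real vector space $L(\A_k)/L(\A_k)^1$.

For $w\notin S$, the centre of $L(k_w)$ acts on the Jacquet module through a finite-dimensional algebra. It acts on $\mathcal F$ through a lattice of translations, and two places of different residue characteristics give a dense group of translations. So $\mathcal F$ is a finite-dimensional space of exponential polynomials, and has a one-dimensional quotient.

Thus $\Sigma^S$ embeds in the representation induced from some $\otimes_i\,\sigma_i|\cdot|^{x_i}$, with $\sigma_i$ cuspidal and $x_i$ real. The exponential of (1.1) has a pole at $s=1-2\min x_i$, so $\min x_i\ge0$. Dually $\max x_i\le0$. So the induced representation is unitary and irreducible. \qed

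\section{\bf Base change and induction modulo Theorems E and F}

\st{Proposition 2.1}{Let $\Sigma$ be a datum of rank $n$ over a totally real field $F$, whose character twists have functional equations as in Lemma 1.3. Let $N\ge2n+1$ be odd. Suppose that for every large prime $d$, with $K=F(\sqrt{-d})$, there are local conditions of rank $N$ away from any given finite set of primes such that $L(s,\tau\times\Sigma_K\otimes\eta)$ is nice for all RACSDC $\tau$ satisfying them and all $\eta$ of finite order. Then $\Sigma$ is automorphic.}

\pf Write $N=2(n+r)+1$ and put $\Sigma_\chi=\Sigma\oplus\chi^{\oplus r}$, with $\chi$ a character of finite order. Choose an inert place $v_0$ of odd residue characteristic at which $\Sigma_\chi$ is unramified, and a global $\eta$ whose component at $v_0$ is as in Theorem E. Apply Theorem E to $\Sigma_{\chi,K}\otimes\eta$. Two choices of $(T,v_0)$ with disjoint residue characteristics show that $\Sigma_{\chi,K}$ agrees with an isobaric representation at all finite places.

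By Lemma 1.2, $\Sigma_\chi$ agrees with an isobaric $\Xi_\chi$ at all finite places. For $\chi\ne1$, the identity $\Xi_1\boxplus\chi^{\boxplus r}=\Xi_\chi\boxplus1^{\boxplus r}$ shows that $\Xi_1=\Xi\boxplus1^{\boxplus r}$ with $\Xi$ isobaric. Now apply Lemma 1.3. \qed

\medskip

{\it Proof of Theorem A}. Suppose first that $E$ is totally real, and let $\Sigma=\Ind_E^F\Pi$. Take a large prime $N$ and the local conditions of Theorem F. Then
$$L(s,\tau\times\Sigma_K\otimes\eta)=L(s,\tau_{EK}\times\Pi_{EK}\otimes\eta_{EK}).$$
This is nice because $\tau_{EK}$ is cuspidal of rank $N>m$. The character twists of $\Sigma$ and $\Sigma_K$ give standard $L$-functions over $E$ and $EK$. So $\Sigma$ is automorphic.

Next apply Proposition 2.1 over $E$ to $\Sigma=\pi_E$. Let $K=E(\sqrt{-d})$. Take for $T$ all the places above a prime $t$ which splits completely in $K$ and above which $\pi$ is unramified, with any supercuspidal $\tau^0_v$. Then
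$$L(s,\tau\times\Sigma_K\otimes\eta)=L(s,\Ind_K^F(\tau\otimes\eta)\times\pi).$$
The induced representation is isobaric by [AC] and the previous paragraph. Above $t$ its parameter is a sum of irreducible representations of dimension $N$, so it has no constituent unramified there. Hence the $L$-function is nice. Character twists are Rankin--Selberg $L$-functions in the same way. So $\pi_E$ is automorphic.

If $E$ is CM and $F$ is totally real, compose with the quadratic extension $E/E^+$. If both are CM, apply Lemma 1.4 to the identities
$$\Ind_F^{F^+}(\Ind_E^F\Pi\otimes\chi)=\Ind_E^{F^+}(\Pi\otimes\chi_E),\qquad \Ind_E^{E^+}(\pi_E\otimes\chi_E)=(\Ind_F^{F^+}(\pi\otimes\chi))_{E^+}.$$
\qed

\section{\bf Zeta integrals and Poincar\'e series}

In this section and the next we keep the hypotheses of Theorem E and write $\A=\A_F$. The letters $C,C_1,c,\sigma_0$ denote constants depending only on $n$ and $K$. The value of $C$ may change from line to line.

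Let $V$ be the hermitian space over $K$ with basis $e_1,\dots,e_n,x_0,e_{-n},\dots,e_{-1}$, whose non-zero products are $\langle e_i,e_{-i}\rangle=\langle x_0,x_0\rangle=1$. Let $Y$ be the span of $e_1,\dots,e_n$, viewed also as a vector group over $F$. Put
$$G={\rm U}(V),\qquad H=\{g:gx_0=x_0\},\qquad P=\{g:gY=Y,\ gx_0\in x_0+Y\}.$$
Then $Q=P\cap H$ is the Siegel parabolic of $H$, with unipotent radical $U$ and Levi subgroup $\{m(a):a\in\GL(n)/K\}$. The quotient $P/U$ is $\GL(n)\ltimes Y$, the mirabolic subgroup of $\GL(n+1)$. Let $r(y)\in P$ be the standard unipotent lift of $y\in Y$, so that $r(y)x_0=x_0+y$.

Let $\sN_n$ be the upper unipotent subgroup of $\GL(n)$, and put $\sN_H=\sN_nU$ and $\sN_G=r(Y)\sN_H$. Let $\psi$ be the generic character of $\sN_G(\A)$ coming from the standard one on $\GL(n+1)$, for an additive character unramified at $v_0$.

We realize $\Sigma$ in its $\psi^{-1}$-Whittaker model, and write $\Sigma^*$ for its conjugate dual. A section of $I(s,\Sigma)=\Ind_Q^H(\Sigma|\det|^{s-1/2})$ satisfies
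$$\phi_s(u\,m(a)h)=|\det a|^{s+(n-1)/2}\,\Sigma(a)\phi_s(h).$$
At a finite place we call it {\it polynomial} if its restriction to a maximal compact subgroup is a polynomial in $q_v^{\pm s}$. For $W$ in the $\psi$-Whittaker model of a generic representation $\tau_v$ of $G(F_v)$, put
$$Z_v(s,W,\phi)=\int_{\sN_H(F_v)\backslash H(F_v)}W(h)\,\phi_s(h)(1)\,dh.$$
We use the following facts from the theory of these integrals ([BS], [CW]). The $L$- and $\gamma$-factors are those of the base change of $\tau_v$.

\begin{enumerate}
\item[(Z1)] For unramified data, $Z_v=L(s,\tau_v\times\Sigma_v)/L(2s,\Sigma_v,{\rm As})$.
\item[(Z2)] For $v$ finite, $Z_v$ is rational in $q_v^{-s}$. Let $M_v(s):I(s,\Sigma_v)\to I(1-s,\Sigma_v^*)$ be the intertwining operator normalized by the Asai $\gamma$-factor; it does not depend on $\tau_v$. Then
$$Z_v(1-s,W,M_v(s)\phi)=\pm\gamma(s,\tau_v\times\Sigma_v,\psi)\,Z_v(s,W,\phi),$$
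where the sign is a fixed power of $\omega_{\tau_v}(-1)$.
\item[(Z3)] At every place, $Z_v$ is not identically zero.
\end{enumerate}

If $v$ is finite and $\tau_v$ is tempered, the usual bounds for Whittaker functions show that $Z_v$ converges absolutely near $\Re s\ge1/2$ for polynomial sections, since the exponents of $\Sigma_v$ are less than $1/2$. Factoring $M_v$ into operators of rank one gives a polynomial $d_v\in1+q_v^{-s}\C[q_v^{-s}]$, with zeros in $|\Re s|\le C$, such that $d_vM_v$ preserves polynomial sections.

Let $\tau$ be a generic cuspidal representation of $G(\A)$ which is a discrete series at infinity and is an unramified twist of $\tau_v^0$ at each $v\in T$. Its base change to $\GL(2n+1)/K$ is RACSDC and is compatible with local base change everywhere ([KK], [Mok]). Hence $\tau$ is tempered at the finite places ([Ca]), and $L(s,\tau\times\Sigma)$ is nice by hypothesis.

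\medskip

{\bf The fixed data.} Let $S_0$ consist of the infinite places and the places above the residue characteristics of $T\cup\{v_0\}$. For $v\in S_0$ we fix a function $f_v$ on $G(F_v)$ and a flat section $\phi_v$ such that
$$z_v(s)=\int_{Y(F_v)}\int_{H(F_v)}f_v(r(y)h)\,\psi^{-1}(y_n)\,\phi_{v,s}(h)(1)\,dh\,dy$$
is not identically zero. Note that $z_v$ is the zeta integral of the function $g\mapsto\int_{\sN_G}f_v(ug)\psi^{-1}(u)du$.

Treat the infinite places together. Let $A$ be a large number, to be fixed in section 4 in terms of $n$ and $K$. Choose a generic discrete series $\pi_\infty$ of $G(F_\infty)$ so regular that its $K$-finite matrix coefficients are $O(\|g\|^{-A})$ ([TV]). Integrating these coefficients over $\sN_G$ gives its Whittaker model ([BP, Theorem 7.2.1]). By (Z3) we can choose a $K$-finite coefficient $f_\infty$, with Whittaker function $W_\infty$, and $K$-finite flat sections $\phi_\infty$ for $\Sigma_\infty$ and $\phi^*_\infty$ for $\Sigma^*_\infty$, such that
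$$z_\infty(s)=Z_\infty(s,W_\infty,\phi_\infty)\quad{\rm and}\quad z^*_\infty(s)=Z_\infty(1-s,W_\infty,\phi_\infty^*)$$
are both non-zero. By the decay of $f_\infty$, they are holomorphic and bounded in a strip $|\Re s|\le\sigma_1$, where $\sigma_1\to\infty$ with $A$. We shall not need an archimedean functional equation.

For $v\in T$, let $f_v$ be a coefficient of $\tau_v^0$, cut off to the elements with one given value of $|\det|$. By (Z3) we can arrange that $z_v\ne0$. At the other finite places of $S_0$, take $\phi_{v,s}(1)(1)\neq0$, and let $f_v$ be the indicator function of a small principal congruence subgroup.

At $v_0$ we make a specific choice of section. Let $J\subset H(\mathcal O_{v_0})$ be the stabilizer of $Y$ modulo $v_0$, and let $\chi_J$ be $\eta$ composed with the determinant of $J$ on this reduction. Let $\phi_{v_0}$ be supported on $QJ$ and equal to $\chi_J\cdot\xi^0$ on $J$, where $\xi^0$ is the twist of the spherical vector.

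\st{Lemma 3.1}{If $M_{v_0}(s)\phi_{v_0}$ is non-zero at $h$, then $h^{-1}Y$ and $Y$ are perfectly paired modulo $v_0$.}

\pf Put $\eta^*(t)=\eta(\bar t)^{-1}$. This differs from $\eta$ on the units. The double cosets $Q\backslash H/J$ are represented by the elements $w_i$, $0\le i\le n$, which interchange $e_l$ and $e_{-l}$ for $l>i$. The section $M_{v_0}\phi_{v_0}$ transforms under $J$ by $\chi_J$. So its value at $w_i$ transforms under the Iwahori subgroup of $\GL(n)$ by
$$a\mapsto\prod_{l\le i}\eta(a_{ll})\prod_{l>i}\eta^*(a_{ll}).$$
But $\Sigma^*_{v_0}$ is an unramified principal series twisted by $\eta^*$. So this value is zero unless $i=0$. \qed

\medskip

Let $\gamma_\infty(s)=\gamma(s,\pi_\infty\times\Sigma_\infty,\psi)$, and let $q(s)$ be a non-zero polynomial cancelling its poles in $|\Re s|\le\sigma_1$. For $\lambda>0$ put
$$\beta(s)=\lambda^se^{s^2}q(s)z_\infty^*(s),\qquad\beta^*(s)=\pm\lambda^se^{s^2}q(s)\gamma_\infty(s)z_\infty(s).$$
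The sign is the product over the finite places of the signs in (Z2). For automorphic $\tau$ it depends only on $\tau_\infty=\pi_\infty$.

\medskip

{\bf Poincar\'e series.} Let $f=f_\infty f_{\rm fin}$ be a function on $G(\A)$, and let $\Phi$ be a function on $H(\A)$ transforming on the left under $\sN_H(\A)$ by $\psi^{-1}$. Let $W_f$ be the $\psi$-Whittaker coefficient of $\sum_{\gamma\in G(F)}f(\gamma g)$, and put
$$
Z(f,\Phi)=\int_{\sN_H(\A)\backslash H(\A)}W_f\,\Phi=\sum_{\gamma\in G(F)/\sN_G(F)}\int\!\!\int f(\gamma uh)\psi^{-1}(u)\Phi(h)\,du\,dh,\leqno(3.2)
$$
where $u$ runs over $\sN_G(\A)$. Let $\Theta(f,\Phi)$ be the part of this sum with $\gamma\in P(F)$.

Put $\nu(g)=\|g^{-1}(e_1\wedge\dots\wedge e_n)\|^{-1}$, using an adelic height on $\wedge^nV$. This is left invariant under $P(F)$ and $\sN_G(\A)$. Write $h\in H(\A)$ as $u\,m(t)k$ in the Iwasawa decomposition, and put $y_i=t_i/t_{i+1}$ with $t_{n+1}=1$. Then $\nu(h)\asymp|\det t|=\prod|y_i|^i$. Put
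$$\mathcal G(h)=\prod_{i,w}\max(|y_i|_w,|y_i|_w^{-1})^c,$$
with $c$ so large that every flat section of $I(s,\Sigma)$ or $I(s,\Sigma^*)$ satisfies $\phi_s(h)(1)\ll\nu(h)^{\Re s}\mathcal G(h)$. Put $\|f_\infty\|=\sum_D\sup_g\|g\|^C|Df_\infty(g)|$, where $D$ runs over a basis of the left invariant differential operators of order at most $C$.

\st{Lemma 3.3}{Let $\sigma_0$ be large enough. Suppose that $|\Phi|\le\nu^{\sigma_0}\mathcal G$. Suppose that $f_{\rm fin}$ is bounded by $1$, is supported in a fixed compact set, and is right invariant under the principal congruence subgroup of level $q\in\Z_{>0}$. Then the terms of (3.2) have absolute values summing to $O(q^C\|f_\infty\|)$.}

\pf The sum $\sum_\gamma|Df(\gamma g)|$ is $O(\|f_\infty\|)$ uniformly in $g$, because $G(F)$ is discrete. Consider the Whittaker function of each term at $m(t)k$. By right invariance, it vanishes unless each $qy_i$ has bounded denominator. Differentiating along the simple root groups makes it decay like any fixed power of $(1+|y_i|_w)^{-1}$ at the infinite places. The sum is therefore bounded by $\|f_\infty\|$ times a product of $n$ Tate integrals in the $y_i$. These converge for large $\sigma_0$, and are $O(q^C)$. \qed

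\medskip

Now let $f=\otimes f_v$ and $\phi=\otimes\phi_v$ be as follows. On $S_0$ they are the fixed data, except that the $f_v$ may be translated on the left. Outside $S_0$ the $f_v$ lie in $C_c^\infty$ and the $\phi_v$ are polynomial. Everything is unramified outside a finite set $S\supset S_0$. Put
$$\mathcal D(s)=L^S(2s,\Sigma,{\rm As})\prod_{v\in S,\ v\nmid\infty}d_v(s).$$
We take $\sigma_0$ so large that $\mathcal D^{\pm1}$ are absolutely convergent Dirichlet series for $\Re s\ge\sigma_0$, whatever $S$ may be. Let $\phi^*_{1-s}$ be the section equal to $\phi^*_\infty$ at infinity, to $d_vM_v\phi_v$ at the finite places of $S$, and to the spherical section elsewhere. For a Dirichlet polynomial $\mathcal E(s)$ put
\begin{align*}
\Phi_1(h)&=\int_{\Re s=\sigma_0}\beta(s)\mathcal E(s)\mathcal D(s)\,\phi_s(h)(1)\,ds,\\
\Phi^*(h)&=\int_{\Re s=1-\sigma_0}\beta^*(s)\mathcal E(s)L^S(2-2s,\Sigma^*,{\rm As})\,\phi^*_{1-s}(h)(1)\,ds.
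\end{align*}

\st{Lemma 3.4}{$Z(f,\Phi_1)=Z(f,\Phi^*)$.}

\pf The Poincar\'e series of $f$ is bounded, $K$-finite and $\mathfrak z$-finite, and it is cuspidal because of the places in $T$. So it is a finite sum of pure tensors in cuspidal representations $\tau$ which have $\tau_\infty=\pi_\infty$ and satisfy the local condition. The archimedean vector is the same in each term. Hence $W_f$ is a finite sum of products $W_\infty\prod W_v$ belonging to generic $\tau$, and we may treat one such product. By (Z1), the two sides are the integrals of
$$\beta\,\mathcal E\,z_\infty\,L^S(s,\tau\times\Sigma)\prod_vd_v(s)Z_v(s,W_v,\phi_v)$$
and of
$$\beta^*\,\mathcal E\,z_\infty^*\,L^S(1-s,\tau\times\Sigma^*)\prod_vZ_v(1-s,W_v,\phi_v^*),$$
where $v$ runs over the finite places of $S$. These two functions are equal, by (Z2), the global functional equation and the conjugate self-duality of $\tau$. The first is holomorphic and rapidly decreasing in $1/2\le\Re s\le\sigma_0$, and the second in $1-\sigma_0\le\Re s\le1/2$. So we can move the contour. \qed

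\section{\bf Proof of Theorem E}

For a function $\bxi$ on $Y(\A)$ whose values are Whittaker functions on $\GL(n,\A_K)$, put
$$\Lambda(\bxi)=\int_{Y(\A)}\psi^{-1}(y_n)\,\bxi(y)(1)\,dy,\qquad\Theta(\bxi)=\sum_{\gamma\in\sN_n(K)\backslash\GL(n,K)}\Lambda(\gamma\bxi).$$
Here $\GL(n,\A_K)$ acts by $(a\bxi)(y)=\Sigma(a)\bxi(a^{-1}y)$, and $Y(\A)$ acts by translation. The functional $\Theta$ is invariant under $\GL(n,K)\ltimes Y(F)$.

Let $f,\phi$ be as in Lemma 3.4, and put $\Phi(h)=\int_{\Re s=\sigma_0}\beta(s)\phi_s(h)(1)ds$. A change of variables in (3.2) gives
$$
\Theta(f,\Phi)=\Theta(\bxi),\qquad{\rm where}\quad\bxi(y)=\int\beta(s)\int_{H(\A)}f(r(y)h)\phi_s(h)\,dh\,ds.\leqno(4.1)
$$
Let $\bxi_0$ be the function on $Y(F_{S_0})$ given by the same formula from the fixed data on $S_0$. Up to a scalar, its translate by $p\in P(F_{S_0})$ arises by translating $f_{S_0}$ on the left by $p$ and dividing $\lambda$ by $|\det(p|_Y)|$. We call these translates {\it basic functions}.

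Outside $S_0$ we can prescribe the inner integral in (4.1). Let $v\notin S_0$ have residue characteristic $p$, and let $\xi_v\in\Sigma_v$. Let $L_v$ be the standard lattice in $Y(F_v)$, and $U^-$ the unipotent subgroup of $H$ opposite to $U$. Define a polynomial section $\phi_v^j$ by requiring it to be supported on $Q\,U^-(p^{2j})$ and to equal $\xi_v$ on the congruence subgroup $U^-(p^{2j})$. Up to a factor $c_1^jp^{c_2js}$, it is the right translate of $\phi_v^0$ by $m(p)^{\pm j}$.

Let $q$ be a power of $p$ with $q/p^{2j}$ large enough, and let $\mathcal K_v(q)$ be the principal congruence subgroup of $G(F_v)$. Let $f_v$ be the indicator function of $r(y_0)\mathcal K_v(q)$, divided by the volume of $H(F_v)\cap\mathcal K_v(q)$. Then
$$
\int_{H(F_v)}f_v(r(y)h)\phi^j_{v,s}(h)\,dh=1_{y_0+qL_v}(y)\,\xi_v.\leqno(4.2)
$$
Unramified data give $1_{L_v}$ times the spherical vector. So by Lemma 3.3, $\Theta(\bxi_1\otimes b\,\xi)$ converges absolutely for every basic $\bxi_1$, every $b\in C_c^\infty(Y(\A^{S_0}))$ and every $\xi\in\Sigma^{S_0}$.

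\st{Proposition 4.3}{Suppose that $A$ is large enough in terms of $n$ and $K$. Let $\bp$ be a set of one or two rational primes not lying below $S_0$. Fix a basic $\bxi_1$, a vector $\xi\in\Sigma^{S_0}$, a test function $b^\bp$ away from $S_0$ and $\bp$, and a lattice $\Omega\subset Y(F_\bp)$. Then the distribution
$$D(b_\bp)=\Theta(\bxi_1\otimes b_\bp b^\bp\,\xi)$$
on $\Omega$ is a finite measure concentrated on the countable set $Y(F)\cap\Omega$. When $\bxi_1$ is translated by $a\in\GL(n,K_\infty)$, the mass of $D$ at $0$ is continuous and of polynomial growth in $a$.}

\pf By linearity we may assume that $\xi$ and $b^\bp$ are pure tensors, realized by fixed pairs $(f_v,\phi_v)$ at the places away from $\bp$. Let $L\subset Y(F_\bp)$ be the standard lattice, and put $q_m=\prod_{p\in\bp}p^{\lfloor m/\log p\rfloor}$. Each factor of $q_m$ has size about $e^m$. A {\it ball of level $m$} is a coset of $q_mL$ in $\Omega$.

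Say that $y\in Y(F)$ has height at most $t$ if it has a denominator at most $t$ and all conjugates of its coordinates have absolute value at most $t$. Let $\mathcal Y_m$ be the set of points of $Y(F)\cap\Omega$ of height at most $e^{m/4}$. For large $m$, the points of $\mathcal Y_{m+1}$ lie in distinct balls of level $m$. We claim that
$$
\sum_B|D(1_B)|\ll e^{-m},\leqno(4.4)
$$
where $B$ runs over the balls of level $m$ which do not meet $\mathcal Y_m$. Implied constants may depend on the fixed data but not on $m$.

Granting this, let $D_m=\sum_{y\in\mathcal Y_m}D(1_{y+q_mL})\,\delta_y$. By (4.4) at levels $m$ and $m+1$, the total variation of $D_{m+1}-D_m$ is $O(e^{-m})$. Also $D_m(b)\to D(b)$ for each locally constant $b$. This proves the first assertion.

\medskip

To prove (4.4), divide the balls $B$ into balls $B'=y'+q_{2m}L$ of level $2m$. There are $O(e^{Cm})$ of these. Put $R=e^{\epsilon m}$. The large constant $C_1$ and then the small constant $\epsilon$ will be chosen below, in terms of $n$ and $K$ only.

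Fix $p\in\bp$, and let $j$ be minimal with $p^{2j}\ge R^{C_1}$. Realize $1_{B'}\xi_\bp$ by (4.2), using $\phi^j_v$ above $p$ and fixed sections above the other prime. Then $D(1_{B'})=\Theta(f,\Phi)$. The function $f_{\rm fin}$ has level and size $O(e^{Cm})$, and is supported in a fixed compact set.

Let $\mathcal E$ be the Dirichlet series $\mathcal D^{-1}$ truncated at length $R^{C_1}$. Moving contours gives, for $\sigma_0\le\sigma\le\sigma_1$,
$$
\Phi_1\ll\nu^\sigma\mathcal G,\qquad\Phi-\Phi_1\ll R^{C_1(\sigma_0-\sigma)}\nu^\sigma\mathcal G,\qquad\Phi^*\ll(R^{CC_1}\nu)^\sigma\mathcal G.\leqno(4.5)
$$
For the last bound, note that $M_v$ commutes with right translation by $m(p)^{\pm j}$, which changes $\nu$ and $\mathcal G$ by factors at most $p^{Cj}$.

Call a quantity {\it negligible} if it is $O(e^{Cm}R^{-A'})$, where $A'\to\infty$ with $A$. By Lemma 3.3 and the decay of $f_\infty$, we may cut $f_\infty$ off smoothly to $\|g\|\le R$ with negligible error, in any of the integrals below. After this has been done, a term of (3.2) can be non-zero only if $g=\gamma uh$ lies in the support of $f$ for some $u$ and some $h$ in the support of the second argument. In that case $\nu(h)=\nu(\gamma^{-1}g)$, so that
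$$
\text{the subspace $\gamma Y$ has height }O(R^C/\nu(h)).\leqno(4.6)
$$

{\it Step 1: $\Theta(f,\Phi-\Phi_1)$ is negligible.} For $\gamma\in P(F)$ we have $\nu(h)=\nu(g)\ll R^C$. If $C_1\ge C+1$, then on this region (4.5) gives $\Phi-\Phi_1\ll R^{\sigma_0-\sigma_1}\nu^{\sigma_0}\mathcal G$. Apply Lemma 3.3.

\smallskip

{\it Step 2: $Z(f,\Phi_1)-\Theta(f,\Phi_1)$ is negligible.} By (4.5) we may restrict to $\nu(h)\ge1/R$. Then $\gamma Y$ has height $O(R^C)$. Above $p$ we have $h\in Q\,U^-(p^{2j})$ and $g\in r(y')\mathcal K(q_{2m})$. So $\gamma Y=gh^{-1}Y$ is within $p$-adic distance $O(R^{-C_1})$ of $Y$. Two distinct rational subspaces of height $O(R^C)$ cannot be this close when $C_1$ and $m$ are large. Hence $\gamma Y=Y$.

Now $\gamma x_0\in\zeta x_0+Y$ for some $\zeta\in K$, and $\zeta$ is the $x_0$-coordinate of $gx_0$. So $\zeta$ has bounded denominator, has size $O(R)$, and is congruent to $1$ modulo $q_{2m}$ up to a bounded factor. Therefore $\zeta=1$ and $\gamma\in P(F)$.

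\smallskip

{\it Step 3: $Z(f,\Phi^*)$ is negligible.} By (4.5) we may restrict to $\nu(h)\ge R^{-CC_1-1}$. We show that no term survives. By (4.6), the subspace $Y'=\gamma Y$ has height $O(R^{CC_1})$.

At $v_0$, the element $g$ lies in $P(F_{v_0})$ times the principal congruence subgroup, so $g^{-1}Y\equiv Y$ modulo $v_0$. Also $g^{-1}Y'=h^{-1}Y$. By Lemma 3.1, $Y$ and $Y'$ are perfectly paired. Let ${\rm pr}$ be the projection of $V$ onto $Y$ along $Y'^\perp$. It is a rational matrix of height $O(R^{CC_1})$, and we choose $\epsilon$ so that this is $O(e^{m/5})$.

The vector $gx_0=\gamma ux_0$ is orthogonal to $Y'$, so ${\rm pr}(gx_0)=0$. Above $\bp$, it is congruent to $x_0+y'$ modulo $q_{2m}$ times a fixed lattice. Hence, for large $m$, the rational point $-{\rm pr}(x_0)$ lies in $y'+q_mL=B$ and has height at most $e^{m/4}$. This contradicts the choice of $B$.

\smallskip

By the three steps and Lemma 3.4, $D(1_{B'})$ is negligible. The constants $C$, $C_1$ and $\epsilon$ do not depend on $A$, $\bp$ or $\xi$. So one sufficiently large $A$ gives (4.4) in all cases.

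Finally, the vanishing of terms in Steps 2 and 3 does not depend on $f_\infty$ or $\beta$. The error terms are bounded by weighted supremum norms of derivatives of $f_\infty$, times integrals of $|\beta|$ and $|\beta^*|$ on vertical lines. These grow polynomially under translation by $a$. Each $D_m(\{0\})$ is continuous in $a$ and of polynomial growth, by Lemma 3.3. This gives the second assertion. \qed

\medskip

{\it End of the proof of Theorem E}. Fix a prime $p$ not below $S_0$, and consider the mass at $0$ in Proposition 4.3 for $\bp=\{p\}$, as a linear form in $b^p$. Apply the proposition also with $\bp=\{p,p'\}$. As $Y(F)$ injects into $Y(F_p)$, this linear form depends on $b_{p'}$ only through $b_{p'}(0)$. This holds for every $p'$, so the mass is
$$\mu(\bxi_1,\xi)\,b^p(0),$$
with $\mu$ linear in $\xi$. The invariance of $\Theta$ gives $\mu(\gamma\bxi_1,\Sigma(\gamma)\xi)=\mu(\bxi_1,\xi)$ for $\gamma\in\GL(n,K)$.

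We check that $\mu\ne0$. We have
$$\Lambda(\bxi_0\otimes b\,\xi)=\xi(1)\int b(y)\psi^{-1}(y_n)\,dy\ \int\beta(s)\prod_{v\in S_0}z_v(s)\,ds.$$
By Mellin inversion in $\lambda$, this is non-zero for suitable $\lambda$, $b$ and $\xi$. It is the Whittaker coefficient of the function $u\mapsto\Theta(u(\bxi_0\otimes b\,\xi))$ on the mirabolic group ([CPS, \S6]). So $\Theta$ is non-zero on some translate. By Proposition 4.3, some rational point then carries non-zero mass, and we may move this point to $0$ by the invariance under $Y(F)$. Thus $\mu(\bxi_1,\cdot)\ne0$ for some basic $\bxi_1$.

Now put
$$\Psi_\xi(a)=\mu\big(a_{S_0}\bxi_1,\ \Sigma(a^{S_0})\xi\big),\qquad a\in\GL(n,\A_K).$$
This function is left invariant under $\GL(n,K)$ and right invariant under a compact open subgroup of the finite adelic points. It is continuous and of polynomial growth in $a_\infty$. The map $\xi\mapsto\Psi_\xi$ is non-zero and is equivariant outside $S_0$. It stays non-zero after convolution with a suitable test function at infinity, and then Lemma 1.5 applies. \qed

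\section{\bf Lifting theorems and residual images}

Let $N\ge5$ be prime. For a RACSDC representation $\tau$ and $\iota:\overline\Q_\ell\simeq\C$, let $r_\iota(\tau)$ be the associated Galois representation. It is compatible with $\tau$ at all finite places ([BLGGT, Theorem 2.1.1], [Ca]). A Galois representation is {\it automorphic} if it has this form. For representations which stay irreducible, automorphy is insensitive to solvable CM extensions ([BLGGT, Lemma 2.2.2]). {\it Weight zero} means Hodge--Tate weights $0,\dots,N-1$.

As in [BLGGT, \S\S1.3--1.4], we write $\rho\sim\rho'$ for local representations with the same reduction which lie on a common geometric component of the lifting ring. Above $\ell$, the ring meant is the potentially crystalline one. A finite group $\Gamma\subset\GL(N,\overline\F_\ell)$ is {\it adequate} if $H^1(\Gamma,\overline\F_\ell)=0$, if $H^1(\Gamma,\mathfrak{gl}_N/{\rm scalars})=0$, and if its semisimple elements span the matrix algebra.

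Let $k$ be a CM field, with $\zeta_\ell\notin k$ if $\ell$ is odd. Let $r=r_\iota(\tau)$ be automorphic over $k$. Let $r'$ be a regular algebraic representation with the same polarization and the same irreducible reduction $\bar r$. We use three theorems.

\begin{enumerate}
\item[(L1)] Suppose that $\ell>2N+2$ and that $\bar r$ is irreducible over $k(\zeta_\ell)$. Then $r'$ is automorphic if either (a) $r\sim r'$ at all finite places, or (b) $r$ and $r'$ are potentially diagonalizable above $\ell$ ([BLGGT, Theorems 2.3.1 and 4.2.1]).
\item[(L2)] Let $\ell$ be any prime. Suppose that $\bar r(\Gal(\bar k/k(\zeta_\ell)))$ is adequate and contains a regular semisimple element. If $\tau$ is $\iota$-ordinary and $r'$ is ordinary, then $r'$ is automorphic. For odd $\ell$ see [Th1, Theorem 9.1] and [Th3, \S7]. For $\ell=2$ this is [BCGP2, Theorem 5.7.14] after the usual solvable base change; there is no condition at infinity because $N$ is odd.
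\item[(L3)] Let $\ell$ and $\bar r$ be as in (L1), with $r$ potentially diagonalizable above $\ell$. Let $S$ be a finite set of places of $k^+$, split in $k$, containing those above $\ell$ and those where $\bar r$ ramifies. At one place over each $v\in S$ choose a lift $\rho_v$ of $\bar r$, regular and potentially diagonalizable if $v|\ell$. Then $\bar r$ has an automorphic lift $r''$, unramified outside $S$, with $r''\sim\rho_v$ for all $v\in S$ ([BLGGT, Theorem 4.4.1]).
\end{enumerate}

We apply (L3) only with $\rho_v$ generic for $v\nmid\ell$. Then $r''$ has the same inertial type and monodromy as $\rho_v$ ([BLGGT, \S1.3]).

We also need some local facts. Fontaine--Laffaille representations and sums of crystalline characters are potentially diagonalizable. A representation of weight zero which is a twist of the Steinberg representation at all places above $\ell$ is ordinary ([Ge]). Two lifts with the same reduction satisfy $\rho\sim\rho'$ in each of the following cases:
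\begin{itemize}
\item both are unramified;
\item both are Fontaine--Laffaille with the same weights;
\item both are of unramified Steinberg type, with trivial reduction and $q_v\equiv1$ modulo $\ell$ ([Th2, Proposition 3.17]).
\end{itemize}

The next lemma adds one more case. Le, Le Hung, Levin and Morra [LLLM] prove it for types satisfying a non-explicit genericity condition. We need it for all the Galois conjugates of a type at once, so we run their argument at a fixed parameter.

\st{Lemma 5.1}{Fix $m$, and let $\ell$ be sufficiently large in terms of $m$ and $N$. Let $\rho,\rho'$ be potentially crystalline representations of $\Gal(\overline\Q_\ell/\Q_\ell)$ of weight zero, with the same reduction and the same inertial type. Suppose that this type is a sum of $N$ distinct characters of order dividing $m$. Then $\rho\sim\rho'$ over a finite extension of $\Q_\ell$.}

\pf Over a finite extension, any two lattices in one representation are related by $\sim$ (see the proof of [BLGGT, Lemma 1.4.1]). So we may assume that the reduction is semisimple. It is then enough to show that the lifting ring of the given weight and type is a domain over every large coefficient ring $\mathcal O$.

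For large $\ell$ the type lies as deep in its alcove as we please. So by [LLLM, Theorem 7.3.2(1)], this ring is, up to formal variables, a quotient of the same dimension of the completed local ring of the local model $M(\eta,\nabla_{\bf a})$ at a torus-fixed point. The entries of ${\bf a}$ are the exponents of the characters of the type, as powers of a fundamental character of niveau $f$, divided by $1-\ell^f$. They are of the form $-i/m$ with $0\le i<m$, so we may fix ${\bf a}$ independently of $\ell$.

By [LLLM, \S\S3.3--3.4], a chart of the local model at the fixed point is the flat closure of ${\rm Spec}\,\mathcal A_{\mathcal O}/(z+\ell)$. Here $\mathcal A$ is a finitely generated domain over a ring $\Z[1/M]$, independent of $\ell$. It is positively graded, with vertex the fixed point; $z$ is homogeneous of positive degree; and the fibres over $z\neq0$ are open in a flag variety.

Let $\tilde{\mathcal A}$ be the normalization of $\mathcal A[y]/(y^w-z)$. For $w$ sufficiently divisible, $\tilde{\mathcal A}/y$ is reduced over $\Q$, and hence geometrically reduced modulo all large $\ell$. As $\tilde{\mathcal A}$ is graded and geometrically integral, it has a single point over the vertex. Let $\mathcal O$ contain $\varpi$ with $\varpi^w=-\ell$. For large $\ell$, the ring $\tilde{\mathcal A}_{\mathcal O}/(y-\varpi)$ is flat, with smooth generic fibre and reduced special fibre. So it is normal, and its completion at that point is a domain. This completion has the same generic fibre as the completion of the local model. \qed

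\st{Lemma 5.2}{Let $\bar r$ be irreducible of dimension $N$. Suppose that $r$ is crystalline at some place above $\ell$ which is unramified over $\Q$, with Hodge--Tate weights in an interval of length $h\ge1$. If $\ell>Nh+2$, then $\bar r$ is irreducible over $k(\zeta_\ell)$.}

\pf Otherwise $\bar r\simeq\bar r\otimes\omega^a$, where $\omega$ is the cyclotomic character and $a=(\ell-1)/N>h$. After a twist, Fontaine--Laffaille theory shows that each character of tame inertia in $\bar r$ has all its base $\ell$ digits in $[0,h]$. Multiplication by $\omega^a$ moves these digits into $[a,a+h]\subset[h+1,\ell-2]$. This is impossible. \qed

\st{Lemma 5.3}{Let $s={\rm diag}(s_1,\dots,s_N)\in\GL(N,\overline\F_\ell)$ be such that the monomials $\prod s_i^{m_i}$, $0\le m_i\le N^2$, are distinct. Suppose that the finite group $\Gamma\subset\GL(N,\overline\F_\ell)$ has an irreducible normal subgroup $\Gamma_0$ generated by conjugates of $s$. Then $\Gamma$ is adequate.}

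\pf If $\ell=N$, an irreducible group is adequate unless it has an abelian normal subgroup of index $N$ ([GHT, Theorem 1.7]). Such a subgroup would contain $\Gamma_0$. So assume $\ell\ne N$.

Given conjugates $g_isg_i^{-1}$ lying in $\Gamma_0$, consider the word $w(x)=\prod_ig_ix_ig_i^{-1}$ in diagonal matrices $x_i$. By the hypothesis on $s$, a polynomial in $x$ of degree at most $N^2$ in each entry is zero if it vanishes whenever all $x_i\in\langle s\rangle$. The discriminant of $w(x)$ is a non-zero polynomial of degree at most $N^2-N$ in each entry. Hence:

\smallskip
\noindent $(*)$ A function linear in each $x_i$ is zero if it vanishes at all $x$ with entries $x_i\in\langle s\rangle$ for which $w(x)$ is regular semisimple.
\smallskip

Applied to linear forms in $w(x)$, this shows that the semisimple elements of $\Gamma_0$ span the matrix algebra.

The tori containing the given conjugates of $s$ generate a connected irreducible subgroup of maximal rank, which must be $\GL(N)$. So for $g\in\Gamma$, the discriminant of $g\,w(x)$ is a non-zero polynomial for some word. Thus $g\Gamma_0$ contains an element of order prime to $\ell$, and $\Hom(\Gamma,\overline\F_\ell)=0$.

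A class in $H^1(\Gamma,\mathfrak{gl}_N)$ gives a lift of $\Gamma$ to the dual numbers. It sends $g_isg_i^{-1}$ to $\tilde g_is\tilde g_i^{-1}$ for some lift $\tilde g_i$ of $g_i$. It does not change the trace of an element of order prime to $\ell$. Apply $(*)$ to the infinitesimal part of ${\rm tr}\prod\tilde g_ix_i\tilde g_i^{-1}$. We find that no trace on $\Gamma_0$ changes, so the class vanishes on $\Gamma_0$. By Schur's lemma it comes from $\Hom(\Gamma,\overline\F_\ell)=0$. Finally, the scalars are a direct summand of $\mathfrak{gl}_N$. \qed

\section{\bf Proof of Theorem F}

The field $EK$ contains no $\zeta_\ell$ with $\ell$ odd. Indeed, otherwise $EK=E(\zeta_\ell)$; ramification forces $\ell=d$, and then the degree is $d-1>2$.

Choose distinct primes $b,b'\equiv1$ modulo $N$, unramified in $EK$. Choose distinct primes $t_1,t_2$ which split completely in $EK$ and have order $N$ modulo both $b$ and $b'$. We take them larger than $N^2$, outside the given finite set, and large enough for Lemma 5.1 with $m=bb'$. Let $\theta_i$ be a character of $\F_{t_i^N}^*$ of order $bb'$. Let $T$ be the set of all places of $F$ above $t_1t_2$. For $v|t_i$, let $\tau_v^0$ be a depth zero supercuspidal representation of inertial type $\oplus_j\theta_i^{t_i^j}$. This is our local condition.

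We shall pass to solvable totally real extensions $F'/F$ in which $t_1$ and $t_2$ split completely. We keep them linearly disjoint from $EK(\zeta_{t_1-1})$. Then $EKF'$ still contains no $\zeta_\ell$ with $\ell$ odd, since such an $\ell$ would divide $t_1-1$.

Let $\tau$ be RACSDC over $KF'$ and satisfy the local condition above $T$. For every $\ell$ and $\iota$, the reduction of $r_\iota(\tau)$ is irreducible over $EKF'$. Indeed, it is irreducible locally above a prime $t_i\ne\ell$, because one of $b,b'$ differs from $\ell$.

Call $\tau$ {\it good} if $r_\iota(\tau)$ is automorphic over $EKF'$. By local-global compatibility, this means that $\tau_{EKF'}$ is cuspidal automorphic. So goodness does not depend on $\iota$, and it is preserved by ${\rm Aut}(\C)$ ([Cl]). It is also unchanged by the solvable extensions just described. We must show that a given $\tau^{(1)}$ over $K$ is good.

There is a good $\tau^{(2)}$ over $K$. To construct it, let $M/K$ be a cyclic CM extension of degree $N$, coming from $F$, in which the places of $T$ are inert. Choose a conjugate self-dual Hecke character of $M$ with regular algebraic infinity type, whose restriction to the units above each $\tilde v$ is $\theta_i$. This amounts to extending a character from a closed subgroup of the compact adelic quotient of ${\rm U}(1)$. Let $\tau^{(2)}$ be its automorphic induction. It is good by [AC], applied to $EM/EK$.

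\medskip

{\bf Step 1: reduction to weight zero.} Choose a large prime $\ell_0$, split completely in $EK$, above which both $\tau^{(i)}$ are unramified and Fontaine--Laffaille. Lemma 5.2 applies to their reductions $\bar r^{(i)}$ over $EK$.

By [CHT, Lemma 4.1.2] we can choose $F_1\ne\Q$ as above, disjoint from the fields cut out by the $\bar r^{(i)}$ and $\zeta_{\ell_0}$ over $EK$, with the following properties. The extension $K_1=KF_1$ of $F_1$ is unramified at all finite places. Each place outside $T$ which divides $\ell_0$, or lies above a ramified place of some $\tau^{(i)}$, splits in $K_1/F_1$. At these places the $\bar r^{(i)}$ and the mod $\ell_0$ cyclotomic character are trivial.

Apply (L3) with the lift $1\oplus\varepsilon^{-1}\oplus\dots\oplus\varepsilon^{1-N}$ above $\ell_0$, where $\varepsilon$ is the cyclotomic character, with the given lifts above $T$, and with trivial lifts at the other bad places. We obtain $\tau_1^{(1)},\tau_1^{(2)}$ over $K_1$, of weight zero, satisfying the local condition and unramified elsewhere. By (L1b) over $EK_1$, $\tau_1^{(i)}$ is good if and only if $\tau^{(i)}$ is.

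\medskip

{\bf Step 2: Steinberg places.} Let $\mathcal P_0$ consist of the primes which are at most $N^2$ or ramify in $EK_1$. Choose a prime $\ell_1>(N^2+1)^N$, different from $t_1$ and $t_2$, which splits completely in $EK_1$. Let $\bar r_1^{(i)}$ be the reductions of $\tau_1^{(i)}$ modulo $\ell_1$. Let $L$ be a Galois number field containing $EK_1(\zeta_{\ell_1},\zeta_{t_1-1})$ over which both $\bar r_1^{(i)}$ are trivial.

There is a real abelian field $Q'$ such that:
\begin{itemize}
\item it is ramified only at large primes which split completely in $L$;
\item $t_1$ and $t_2$ split completely in it;
\item each $p\in\mathcal P_0$ has residue degree divisible by $[L:\Q]$ in it.
\end{itemize}
To see this it suffices, by taking composita, to make the residue degree of one $p$ divisible by one prime power $l^a$. Put $L_e=L(\zeta_{2l^e},t_1^{1/l^e},t_2^{1/l^e})$. By Kummer theory, the degree of $p^{1/l^e}$ over $L_e$ tends to infinity with $e$. For large $e$, choose a large prime $p'$ split completely in $L_e$, with Frobenius of order at least $l^a$ in $L_e(p^{1/l^e})$. Then the subfield of degree $l^e$ in $\Q(\zeta_{p'})$ works.

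Put $F_2=F_1Q'$, $K_2=KF_2$ and $K'=EK_2$. Let $\mathcal P_1$ be $\mathcal P_0$ together with the primes ramified in $Q'$. By construction, each place $w$ of $K_2$ above $\mathcal P_1$ satisfies:
$$
\text{$w$ is split over $F_2$,\quad $q_w\equiv1\bmod\ell_1$,\quad and both $\bar r_1^{(i)}$ are trivial at $w$.}\leqno(6.1)
$$

Let ${\rm U}(1)$ be the norm one torus of $K_2/F_2$. Choose a non-empty finite set $\mathcal W$ of split places of $F_2$, away from all the primes used so far, whose uniformizers generate the class group of ${\rm U}(1)$. Let $\Delta$ be the product of their residue characteristics.

There are only finitely many monic polynomials of degree $N$ over $K_2$ whose roots become integral after multiplication by $\Delta$ and have all conjugates of absolute value $1$. Choose a new prime $p_*$ which splits completely in $LK_2$ and in the splitting fields of all these polynomials. Put $\mathcal P=\mathcal P_1\cup\{p_*\}$. Then (6.1) holds above $\mathcal P$.

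\medskip

{\bf Step 3: places excluding induced representations.} There are only finitely many extensions $M/K'$ of degree $N$ unramified outside $\mathcal P\cup\{t_1,t_2\}$. For each of them choose a place of $K'$, of degree one over $\Q$, such that:
\begin{itemize}
\item it does not split completely in $M$;
\item its norm is $1$ modulo $\ell_1$;
\item its Frobenius is semisimple in both $\bar r_1^{(i)}$.
\end{itemize}
This is possible by Chebotarev's theorem. Indeed, the Galois closure of $M$ is disjoint from $K'(\zeta_{\ell_1})$ and has degree prime to $\ell_1$, and we may replace a Galois element by its prime-to-$\ell_1$ part.

Let $\mathcal U$ be the set of places of $K_2$ below the chosen places. We take their residue characteristics to be distinct, new, and large enough for Lemma 5.1 with $m=\ell_1$. For $u\in\mathcal U$, let $\chi_u$ be a character of order $\ell_1$ of the multiplicative group of the residue field. Put $a_j=(N^2+1)^{j-1}$ for $1\le j\le N$.

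Apply (L3) over $K_2$ with the following lifts. Above $\mathcal P$ take Steinberg lifts, which exist by (6.1). At $u\in\mathcal U$ take a sum of characters of inertial type $\oplus_j\chi_u^{a_j}$. Above $T$ and $\ell_1$ keep the given lifts.

The resulting $\tau_2^{(1)},\tau_2^{(2)}$ belong to the set $\mathcal T$ of RACSDC representations over $K_2$ of weight zero which are unramified twists of Steinberg above $\mathcal P$, have the specified types above $T$ and at $\mathcal U$, and are unramified outside these places and their conjugates. By Lemma 5.2 and (L1b), $\tau_2^{(i)}$ is good if and only if $\tau^{(i)}$ is. So it remains to show that the members of $\mathcal T$ are all good as soon as one of them is.

\st{Proposition 6.2}{Let $\ell$ be any prime and $\iota:\overline\Q_\ell\simeq\C$. Suppose that $\tau,\tau'\in\mathcal T$ have the same residual representation $\bar r$. If $\tau$ is good, then so is $\tau'$.}

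\pf Let $\Gamma$ be the image of $\Gal(\overline\Q/K')$ under $\bar r$, and $\Gamma^1$ that of $\Gal(\overline\Q/K'(\zeta_\ell))$.

Suppose first that $\ell\in\mathcal P\cup\{t_1,t_2\}$. We claim that $\Gamma$ is primitive. Otherwise, as $N$ is prime, it permutes $N$ lines transitively, and the stabilizer of a line defines an extension $M/K'$ of degree $N$. Above $\mathcal U$ and its conjugate, inertia acts through an element of prime order $\ell_1>N$, which fixes every line. So $M$ is one of the fields of Step 3. At the place chosen for $M$, inertia is generated by an element $s$ with distinct eigenvalues, and the decomposition group acts through an abelian group. So the lines are the eigenlines of $s$, and the decomposition group fixes all of them. Thus this place splits completely in $M$, a contradiction.

Let $s$ generate the image of inertia at one of the places chosen in Step 3; there is at least one, since we may always add a place satisfying the last two conditions there. Let $\Gamma_0\subset\Gamma^1$ be the normal closure of $s$ in $\Gamma$. By primitivity $\Gamma_0$ acts isotypically. As $s$ has simple eigenvalues, it acts irreducibly. By the choice of the $a_j$, Lemma 5.3 applies, and $\Gamma^1$ is adequate. If $\ell\in\mathcal P$, then $\tau$ and $\tau'$ are ordinary, and (L2) over $K'$ finishes the proof.

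Now suppose that $\ell\notin\mathcal P$. Then $\ell>N^2$, and $\ell$ is unramified in $K'$. The group $\Gamma^1$ is irreducible. For $\ell=t_i$ we have just seen this. For the other primes it follows from Lemma 5.2, because $F_2\neq\Q$ ensures that $\tau$ is unramified at some place above $\ell$.

Pass to a solvable CM extension of $K'$, disjoint from the field cut out by $\bar r$ and $\zeta_\ell$, with sufficiently large completions at the ramified places. Over this extension $r_\iota(\tau)\sim r_\iota(\tau')$ everywhere. Indeed, away from $\ell$ they are both unramified or both Steinberg with trivial reduction. Above $\ell$ they come from Fontaine--Laffaille representations, or Lemma 5.1 applies. Now use (L1a) and solvable descent. \qed

\medskip

{\bf Step 4: connectedness.} As $N$ is odd, there is a unitary group $G/F_2$ with the following properties ([CHT, \S3.3]). It is attached to a division algebra of degree $N$ over $K_2$ and is compact at infinity. At the places above $\mathcal P\cup\{t_1,t_2\}$ it is the multiplicative group of a local division algebra. At the other finite places it is unramified.

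Let $\mathcal K=\prod\mathcal K_v$ be the full unit group at the division places, an Iwahori subgroup below $\mathcal U$, and hyperspecial elsewhere. Let $\chi$ be the character of $\mathcal K$ given by $\theta_i$ on the residue fields of the division algebras above $t_i$, and by $(\chi_u^{a_j})_j$ on the Iwahori subgroups. Let $\mathcal M$ be the space of functions on $G(F_2)\backslash G(\A_{\rm fin})$ which transform under $\mathcal K$ by $\chi$.

Let $\mathbb T$ be the $\Z[\chi]$-algebra generated on $\mathcal M$ by the spherical Hecke operators at split places. By base change, descent and the Jacquet--Langlands correspondence ([CHT, \S3.3], [Lab, \S5]), the characters of $\mathbb T$ on $\mathcal M$ are exactly those of the members of $\mathcal T$.

For $w\in\mathcal W$, write $\mathcal K\,{\rm diag}(\varpi_w,1,\dots,1)\mathcal K=\coprod h_i\mathcal K$. We claim that for every $g\in G(\A_{\rm fin})$,
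$$
\text{every $\gamma\in G(F_2)\cap gh_i\mathcal Kh_j^{-1}g^{-1}$ is central.}\leqno(6.3)
$$
Otherwise $\gamma$ generates a field of degree $N$ over $K_2$. This field embeds in the local division algebras above $p_*$, so those places do not split in it. But the characteristic polynomial of $\gamma$ is in the list of Step 2, and so it splits completely there.

It follows from (6.3) that all stabilizers are central. They lie in the kernel of $\chi$, because $\mathcal M\ne0$. So $\mathcal M$ has an orthogonal basis $(\delta_x)$, with $\delta_x$ supported on the double coset $x\in X=G(F_2)\backslash G(\A_{\rm fin})/\mathcal K$ and taking roots of unity in $\Z[\chi]$ as values there. In this basis, $\mathbb T$ acts by matrices over $\Z[\chi]$. It also follows from (6.3) that the elements $gh_i$ have distinct images in $X$.

Let $e$ be the projection of $\mathcal M$ onto the good eigenspaces. Goodness is Galois invariant, so $e\in\mathbb T\otimes\Q$. By Proposition 6.2, the eigenforms belonging to one maximal ideal of $\mathbb T$ are either all good or all not good. So $e$ lies in $\mathbb T\otimes\Z_\ell$ for every $\ell$, and hence $e\in\mathbb T$.

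Under every complex embedding of $\Z[\chi]$, the Hecke operators are normal, so $e$ is an orthogonal projection. Its diagonal entries are therefore algebraic integers all of whose conjugates lie in $[0,1]$. So they are $0$ or $1$, and $e$ is diagonal. In other words, $e$ is multiplication by a function $e:X\to\{0,1\}$.

This operator commutes with the Hecke operator at $w\in\mathcal W$, and the $gh_i$ are distinct in $X$. Hence $e(gh_i)=e(g)$, so the function $e$ is right invariant under $G(F_{2,w})$. By strong approximation for the derived group, it factors through the reduced norm to the class group of ${\rm U}(1)$. By the choice of $\mathcal W$, it is constant.

Since $\tau_2^{(2)}$ is good, $e=1$. So $\tau_2^{(1)}$ is good, and hence so is $\tau^{(1)}$. This proves Theorem F, and completes the proof of Theorem A. \qed

\section{\bf Descent and applications}

Let $E/F$ be Galois with group $\Gamma$, where $E$ is totally real or CM. Theorem A applies to all the intermediate extensions. Give the free abelian group on the cuspidal representations over a field the inner product in which they are orthonormal. This inner product is the order of the pole at $s=1$ of a Rankin--Selberg $L$-function. So base change and induction satisfy Frobenius reciprocity. By strong multiplicity one they also satisfy Mackey's formula.

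\st{Proposition 7.1}{Suppose that for each solvable $H\subset\Gamma$ we are given a cuspidal $\pi_H$ over $E^H$, compatibly with conjugation and base change. Let $\Pi$ be the one over $E$. Then the rule
$$[\Ind_H^\Gamma\lambda]=\Ind_{E^H}^F(\pi_H\otimes\lambda),\qquad\lambda\in\Hom(H,\C^*),$$
extends to an additive isometry $V\mapsto[V]$ on the virtual representations of $\Gamma$. If $V$ is irreducible, then $[V]$ is cuspidal and $[V]_E=(\dim V)\,\Pi$.}

\pf As $\Pi$ is cuspidal, no $\pi_H$ is isomorphic to its twist by a non-trivial character of $H$. So by Mackey's formula, the inner product of $[\Ind_H^\Gamma\lambda]$ and $[\Ind_{H'}^\Gamma\lambda']$ is the number of double cosets $HgH'$ such that $\lambda$ and ${}^g\lambda'$ agree on $H\cap gH'g^{-1}$. This is also the inner product of the two induced characters. By Brauer's theorem, the rule extends to a well defined isometry.

The formula for $[V]_E$ holds on generators. If $V$ is irreducible, then $[V]$ has norm one, and this formula shows that its sign is positive. \qed

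\medskip

{\it Proof of Theorem B}. For $H\subset\Gamma$, an $H$-invariant unitary Hecke character of $E$ has a class in $H^2(H,\C^*)$, which vanishes exactly when the character comes from $E^H$. By Tate's theorem that $H^2(\Gal(\overline F/F),\C^*)=0$, every class in $H^2(\Gamma,\C^*)$ comes from an invariant character of finite order.

For solvable $H$, we know the following by [Rj] and [CR]. The representation $\Pi\otimes\chi$ descends to $E^H$ for some $H$-invariant $\chi$. The class $\alpha_H$ of $\chi$ is uniquely determined. The descents of $\Pi\otimes\chi$ form one orbit under $\Hom(H,\C^*)$.

The classes $\alpha_H$ are compatible with restriction and conjugation. By the theorem on stable elements, applied to the Sylow subgroups, they are the restrictions of one class in $H^2(\Gamma,\C^*)$. After twisting by a character with this class, we may assume that $\Pi$ has a descent $\pi_H$ for every solvable $H$. No twist is needed if $H^2(\Gamma,\C^*)=0$. It remains to choose the $\pi_H$ compatibly.

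Let $\sigma_i$ be the constituents of $\Ind_E^F\Pi$, so that $\sigma_{i,E}=e_i\Pi$ for some integers $e_i$. Inducing $\pi_H$ from a Sylow subgroup $H$ shows that $[\Gamma:H]$ is an integral combination of the $e_i$. Hence $\sum n_ie_i=1$ for some integers $n_i$.

Now let $H$ be solvable, and apply Proposition 7.1 to $E/E^H$ and the base changes of $\pi_H$. It shows that the constituents of $\Ind_E^{E^H}\Pi$ are the representations $\pi_H\otimes V$ with $V$ irreducible, and that these are distinct. So $\sigma_{i,E^H}=\pi_H\otimes V_{i,H}$ for a unique representation $V_{i,H}$ of $H$, of dimension $e_i$. Replacing $\pi_H$ by $\pi_H\otimes\lambda$ multiplies $\det V_{i,H}$ by $\lambda^{-e_i}$. Therefore
$$\pi_H\otimes\prod_i(\det V_{i,H})^{n_i}$$
is a descent of $\Pi$ which does not depend on the choice of $\pi_H$. These descents are compatible with conjugation and base change.

Proposition 7.1 now gives a cuspidal $\pi=[1]$ with $\pi_E=\Pi$. Any other descent is a constituent $[V]$ of $\Ind_E^F\Pi$ with $\dim V=1$, and so is a twist of $\pi$. \qed

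\medskip

{\it Proof of Corollary C}. Let $\pi_H$ be the cuspidal representation attached to $r$ over $E^H$, in the unitary normalization. Write $1=\sum n_i\Ind_{H_i}^\Gamma\lambda_i$ with $H_i$ solvable. Then $r=\sum n_i\Ind(r|_{E^{H_i}}\otimes\lambda_i)$ as a virtual representation. So $r$ matches the cuspidal representation $[1]$ of Proposition 7.1.

In case (a), the hypothesis is the potential modularity theorem of Boxer, Calegari, Gee and Pilloni together with their solvable descent ([BCGP1, \S\S9.2--9.3]). Their result, and so ours in this case, relies on Arthur's classification for ${\rm GSp}(4)$. In case (b), the hypothesis is [BLGGT, Theorem 5.4.1 and Lemma 2.2.2]. \qed

\medskip

{\it Proof of Corollary D}. The field $\tilde E$ is totally real or CM. Apply Proposition 7.1 to $\tilde E/F$ with every $\pi_H$ the trivial character. For irreducible $V$, the cuspidal representation $[V]$ has the same local parameters as $V$. For the second assertion, $L(s,\pi_E)=L(s,\Ind_E^F\pi_E)$, and by Frobenius reciprocity $\pi$ is an isobaric summand of $\Ind_E^F\pi_E$. \qed

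\section*{\bf Bibliography}

\begin{description}
\item[{[AC]}] J. Arthur and L. Clozel, {\it Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Studies {\bf 120} (1989).
\item[{[BLGGT]}] T. Barnet-Lamb, T. Gee, D. Geraghty and R. Taylor, Potential automorphy and change of weight, Ann. of Math. {\bf 179} (2014).
\item[{[BS]}] A. Ben-Artzi and D. Soudry, $L$-functions for $U_m\times R_{E/F}\GL_n$ $(n\le[m/2])$, Contemp. Math. {\bf 488} (2009).
\item[{[BP]}] R. Beuzart-Plessis, A local trace formula for the Gan--Gross--Prasad conjecture for unitary groups: the archimedean case, Ast\'erisque {\bf 418} (2020).
\item[{[BR]}] D. Blasius and D. Ramakrishnan, Maass forms and Galois representations, in {\it Galois groups over $\Q$}, MSRI Publ. {\bf 16} (1989).
\item[{[BFL]}] A. Booker, M. Farmer and M. Lee, An extension of Venkatesh's converse theorem to the Selberg class, Forum Math. Sigma {\bf 11} (2023).
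\item[{[BCGP1]}] G. Boxer, F. Calegari, T. Gee and V. Pilloni, Abelian surfaces over totally real fields are potentially modular, Publ. Math. IH\'ES {\bf 134} (2021).
\item[{[BCGP2]}] G. Boxer, F. Calegari, T. Gee and V. Pilloni, Modularity theorems for abelian surfaces, arXiv:2502.20645.
\item[{[Ca]}] A. Caraiani, Local-global compatibility and the action of monodromy on nearby cycles, Duke Math. J. {\bf 161} (2012); Monodromy and local-global compatibility for $l=p$, Algebra Number Theory {\bf 8} (2014).
\item[{[CW]}] Y. Cheng and C.-J. Wang, On gamma factors of generic representations of ${\rm U}_{2n+1}\times{\rm Res}_{E/F}\GL_r$, preprint (2023).
\item[{[Cl]}] L. Clozel, Motifs et formes automorphes, in {\it Automorphic forms, Shimura varieties, and $L$-functions} I (1990).
\item[{[CHT]}] L. Clozel, M. Harris and R. Taylor, Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations, Publ. Math. IH\'ES {\bf 108} (2008).
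\item[{[CR]}] L. Clozel and C.S. Rajan, Solvable base change, J. reine angew. Math. {\bf 772} (2021).
\item[{[CPS]}] J. Cogdell and I. Piatetski-Shapiro, Converse theorems for $\GL_n$, Publ. Math. IH\'ES {\bf 79} (1994).
\item[{[Di]}] L. Dieulefait, Langlands base change for $\GL(2)$, Ann. of Math. {\bf 176} (2012); Automorphy of ${\rm Symm}^5(\GL(2))$ and base change, J. Math. Pures Appl. {\bf 104} (2015).
\item[{[GS]}] S. Gelbart and F. Shahidi, Boundedness of automorphic $L$-functions in vertical strips, J. Amer. Math. Soc. {\bf 14} (2001).
\item[{[Ge]}] D. Geraghty, Modularity lifting theorems for ordinary Galois representations, Math. Ann. {\bf 373} (2019).
\item[{[Gz]}] J. Getz, An approach to nonsolvable base change and descent, J. Ramanujan Math. Soc. {\bf 27} (2012).
\item[{[GHT]}] R. Guralnick, F. Herzig and P.H. Tiep, Adequate subgroups and indecomposable modules, J. Eur. Math. Soc. {\bf 19} (2017).
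\item[{[JPSS1]}] H. Jacquet, I. Piatetski-Shapiro and J. Shalika, Rel\`evement cubique non normal, C. R. Acad. Sci. Paris {\bf 292} (1981).
\item[{[JPSS2]}] H. Jacquet, I. Piatetski-Shapiro and J. Shalika, Rankin--Selberg convolutions, Amer. J. Math. {\bf 105} (1983).
\item[{[JS]}] H. Jacquet and J. Shalika, On Euler products and the classification of automorphic representations I, II, Amer. J. Math. {\bf 103} (1981).
\item[{[KW]}] C. Khare and J.-P. Wintenberger, Serre's modularity conjecture I, Invent. Math. {\bf 178} (2009).
\item[{[KK]}] H. Kim and M. Krishnamurthy, Base change lift for odd unitary groups, in {\it Functional analysis VIII}, Aarhus (2004).
\item[{[Lab]}] J.-P. Labesse, Changement de base CM et s\'eries discr\`etes, in {\it On the stabilization of the trace formula}, International Press (2011).
\item[{[La]}] R.P. Langlands, {\it Base change for $\GL(2)$}, Ann. of Math. Studies {\bf 96} (1980).
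\item[{[LLLM]}] D. Le, B.V. Le Hung, B. Levin and S. Morra, Local models for Galois deformation rings and applications, Invent. Math. {\bf 231} (2023).
\item[{[Li]}] B. Liu, Two alternative proofs of Artin holomorphy and the extended Riemann hypothesis, with applications, arXiv:2612.28560.
\item[{[Ma]}] B. Mazur, Modular curves and the Eisenstein ideal, Publ. Math. IH\'ES {\bf 47} (1977).
\item[{[MW]}] C. Moeglin and J.-L. Waldspurger, {\it Spectral decomposition and Eisenstein series}, Cambridge (1995).
\item[{[Mok]}] C.P. Mok, Endoscopic classification of representations of quasi-split unitary groups, Mem. Amer. Math. Soc. {\bf 235} (2015).
\item[{[Rj]}] C.S. Rajan, On the image and fibres of solvable base change, Math. Res. Lett. {\bf 9} (2002).
\item[{[Ra]}] D. Ramakrishnan, Modularity of solvable Artin representations of GO$(4)$-type, Int. Math. Res. Not. (2002).
\item[{[Th1]}] J. Thorne, On the automorphy of $l$-adic Galois representations with small residual image, J. Inst. Math. Jussieu {\bf 11} (2012).
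\item[{[Th2]}] J. Thorne, Automorphy lifting for residually reducible $l$-adic Galois representations, J. Amer. Math. Soc. {\bf 28} (2015).
\item[{[Th3]}] J. Thorne, A $2$-adic automorphy lifting theorem for unitary groups over CM fields, Math. Z. {\bf 285} (2017).
\item[{[TV]}] P. Trombi and V.S. Varadarajan, Asymptotic behaviour of eigenfunctions on a semisimple Lie group: the discrete spectrum, Acta Math. {\bf 129} (1972).
\item[{[Ve]}] A. Venkatesh, {\it Limiting forms of the trace formula}, thesis, Princeton (2002).
\item[{[Wa]}] J. Wang, Strong Artin conjecture for generalized octahedral representations in $\GL_3$, arXiv:2609.38231.
\item[{[X]}] Langlands base change for Hilbert modular forms over five real quadratic fields, arXiv:2612.48876.
\end{description}

\end{document}
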